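\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,mathtools}
\usepackage{fullpage}

\def\ZZ{\mathbb{Z}} \def\RR{\mathbb{R}}
\def\cC{\mathcal{C}} \def\cG{\mathcal{G}} \def\cU{\mathcal{U}}
\def\fg{\mathfrak{g}} \def\e{\varepsilon}
\def\tX{\widetilde{X}}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[subsubsection]{Definition}

\title[Simple length multiplicities]{The maximal growth of simple length multiplicities in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast the multiplicities in the simple length spectrum of a negatively curved surface can grow. In genus $g$ with $p$ cusps, at most $O((\log L)^{6g-6+2p})$ simple closed geodesics have length $L$, and this order is attained by metrics arbitrarily $C^r$-close to any hyperbolic one. In particular, the bounded multiplicity conjecture of Rivin and Schmutz Schaller does not extend to variable curvature.
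\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}
The aim of this paper is to find the largest possible growth rate for the number of simple closed geodesics of equal length on a negatively curved surface. We first review the problem in constant curvature.

\subsection{Multiplicities on hyperbolic surfaces}
Let $X$ be a surface of genus $g$ with $p$ punctures, and suppose that
$$
n:=6g-6+2p>0.
$$
Given a metric on $X$, we write $m_X(L)$ for the number of simple closed geodesics of length exactly $L$.

The full length spectrum of a hyperbolic surface has unbounded multiplicities \cite{Ran}. In contrast, a conjecture recorded by Schmutz Schaller \cite{Sch}, who attributes it to Rivin, asserts that for hyperbolic metrics $m_X(L)$ is bounded in terms of the topology of $X$. For the modular torus, the bound $m_X(L)\le6$ is the Markov uniqueness conjecture. McShane and Parlier \cite{MP} showed that $m_X(L)\le1$ for a generic hyperbolic metric. Gaster, Mart\'inez-Granado and Simon \cite{GMS} showed that the conjectured bound cannot be polynomial in the Euler characteristic. For the once-punctured torus, Doan, Li and Nguyen \cite{DLN} obtained the following estimate.

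\begin{thm}[\cite{DLN}]\label{thm:dln}
If $X$ is a complete hyperbolic once-punctured torus of finite area, then $m_X(L)\le C(X)(\log L)^2$ for $L\ge2$.
\end{thm}

For general $(g,p)$, the published upper bounds known to us are powers of $L$. On closed surfaces, for instance, the effective count of \cite{EMM} gives $m_X(L)=O(L^{n-\kappa})$ for some $\kappa>0$.

\subsection{The main result}
We call a complete Riemannian metric on $X$ \emph{admissible} if it is of class $C^4$, has negative curvature, and each puncture has a neighborhood isometric to a standard hyperbolic cusp. This includes all hyperbolic metrics of finite area and all smooth negatively curved metrics on closed surfaces. We ask whether multiplicities are bounded for such metrics and, if not, how large they can be. The next two theorems answer both questions.

\begin{thm}\label{thm:upper}
For every admissible metric on $X$ there is a constant $C(X)$, depending on the metric, such that
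$$
m_X(L)\le C(X)\cdot(\log L)^{6g-6+2p},\qquad L\ge2.
$$
\end{thm}

\begin{thm}\label{thm:lower}
Let $\fg_0$ be a smooth admissible metric on $X$, for instance a hyperbolic one.
\begin{itemize}
\item[(a)] For every integer $r\ge4$ there are compactly supported $C^r$ functions $f$, of arbitrarily small $C^r$ norm, such that $e^{2f}\fg_0$ is admissible and satisfies
$$
\limsup_{L\to\infty}\frac{m_X(L)}{(\log L)^{6g-6+2p}}>0.
$$
\item[(b)] Let $\e(L)\to0$ as $L\to\infty$. There are compactly supported smooth functions $f$, arbitrarily $C^\infty$-close to $0$, such that $e^{2f}\fg_0$ is admissible and satisfies
$$
m_X(L)\ge\e(L)(\log L)^{6g-6+2p}
$$
for an unbounded set of $L$.
\end{itemize}
\end{thm}

Thus, for every topological type, the maximal growth is $\log L$ raised to the dimension of the space of measured laminations. The case $(g,p)=(1,1)$ shows that the exponent $2$ of Theorem~\ref{thm:dln} becomes optimal once the metric may be perturbed.

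\subsection{Short intervals and self-intersections}
We derive Theorem~\ref{thm:upper} from a statement about geodesics whose lengths are only approximately equal.

\begin{thm}\label{thm:window}
For every admissible metric on $X$ there is a constant $C$ with the following property. If $L\ge2$ and $0\le\Delta\le1$, the simple closed geodesics with length in $[L,L+\Delta]$ can be divided into at most $C(\log L)^n$ classes, so that two geodesics in the same class meet only at angles at most $CL^{n/2}\Delta^{1/2}$. Moreover, at most $C(\log L)^n$ simple closed geodesics have length in $[L,L+e^{-CL}]$.
\end{thm}

Passing to finite covers gives a polylogarithmic bound on every mapping class group orbit of closed geodesics. Here we do not determine the best exponent.

\begin{cor}\label{cor:nonsimple}
For every $k$ there is an exponent $A=A(g,p,k)$ such that, for every admissible metric and $L\ge2$, at most $C(X,k)(\log L)^A$ closed geodesics with at most $k$ self-intersections have length $L$.
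\end{cor}

\subsection{Comparison with earlier work}
McShane and Rivin \cite{MR} interpreted simple lengths on a punctured torus as values of a norm on $\ZZ^2$, whose unit circle has exponentially small corners. The proof of Theorem~\ref{thm:dln}, which is the result closest to ours, makes this picture quantitative by means of the Farey tree and trace identities. It cuts the circle into $O((\log L)^2)$ nearly straight arcs, and each arc contains few lattice points after dilation by $L$.

For general surfaces, length is convex in train track coordinates \cite[Appendix~A]{MirT}, and the count of Birman and Series \cite{BS} suggests a similar subdivision. However, a nearly flat piece now only confines its lattice points to a hyperplane. We therefore iterate, following the determinant method of Bombieri and Pila \cite{BP} and the induction on dimension of Pila and Wilkie \cite{PW}.

The difficulty is to do this uniformly, since on the subspaces that arise the length may be affine up to an error exponentially small in $L$. We measure each family of geodesics against its own largest crossing angle. Down to that scale, a train track can be unzipped (in the sense of Thurston, see \cite{PH}) without dividing the family. Another $O(\log L)$ steps then force the affine dimension of every part to drop. A volume estimate, Proposition~\ref{prop-volume}, shows that all rounds of the induction together cost no more than the first, up to a constant. This is the source of the sharp exponent. No trace identities are used, so the curvature may vary.

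McShane and Parlier \cite{MP} produce pairs of geodesics of equal length from Dehn twists and the intermediate value theorem. The proof of Theorem~\ref{thm:lower} is a version of their argument with about $(\log L)^n$ independent parameters.

\subsection{The constant curvature problem}
We do not settle the conjecture of Rivin and Schmutz Schaller for hyperbolic metrics, and we do not claim that the exponent $n$ is optimal for them. Theorem~\ref{thm:lower} shows that any smaller exponent must come from a property of hyperbolic metrics that is destroyed by arbitrarily small smooth perturbations.

\subsection{Organization of the paper}
Section~\ref{sec-geodesics} relates crossing angles of geodesics to their cutting sequences. Section~\ref{sec-subdivision} constructs the subdivisions and proves the volume estimate. The determinant argument is in Section~\ref{sec-interpolation}. The upper bounds are proved in Section~\ref{sec-counting}, and Theorem~\ref{thm:lower} in Section~\ref{sec-examples}.

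\subsection{Conventions}\label{sub-conv}
\begin{itemize}
\item Surfaces are connected and oriented. Closed geodesics are primitive and unoriented, and $\ell$ denotes length.
\item We write $A\ll B$ if $A\le CB$, and $A\asymp B$ if $A\ll B\ll A$. These constants, and the positive constants $c,C$, depend only on the metric and on auxiliary data that are fixed once.
\item In an admissible metric, an essential non-peripheral simple closed curve has a unique geodesic representative. It is simple and minimizes length, and two such geodesics are in minimal position; see \cite{FHS}.
\item The number of simple closed geodesics of length at most $T$, and the number of integral multicurves of length at most $T$, are both $\asymp T^n$ for large $T$. For hyperbolic metrics see \cite{Mir}. The general case follows, as an admissible metric is bi-Lipschitz equivalent to a hyperbolic one.
\end{itemize}

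\section{Geodesics and normal curves}\label{sec-geodesics}
Until Section~\ref{sec-examples} we fix an admissible metric. Its curvature $K$ is Lipschitz, and $-b^2\le K\le-a^2$ with $0<a\le b$. We use the usual comparison theorems in the universal cover $\tX$.

\subsection{Divergence of geodesics}
Let $x,y\in\tX$ be at distance $T$. Let $J$ solve $J''+KJ=0$ along $[x,y]$, with $J(0)=0$ and $J'(0)=1$. We set
$$
E(x,y):=1+J(T).
$$
In curvature $-1$ this is comparable to $e^T$.

\begin{lem}\label{lem-divergence}
Let $D\ge1$. The following hold, with constants that may depend on $D$.
\begin{itemize}
\item[(a)] $E(x,y)=E(y,x)$, and $e^{a\,d(x,y)}\ll E(x,y)\ll e^{b\,d(x,y)}$.
\item[(b)] If $y\in[x,z]$, then $E(x,z)\asymp E(x,y)E(y,z)$.
\item[(c)] If $d(x,x'),d(y,y')\le D$, then $E(x,y)\asymp E(x',y')$.
\item[(d)] Let two rays leave $z$ at angle $\theta$, and let $y,y'$ be their points at the same distance from $z$. If $d(y,y')\le D$, then $d(y,y')\ll\theta E(z,y)\ll1$.
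\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from the constancy of the Wronskian and from Sturm comparison.

Suppose that $U_1,U_2\ge a$ solve $U_i'+U_i^2+K_i=0$ on $[t_0,t_1]$. Then $|U_1-U_2|'\le-2a|U_1-U_2|+|K_1-K_2|$, so
$$
2a\int_{t_0}^{t_1}|U_1-U_2|\le|U_1-U_2|(t_0)+\int_{t_0}^{t_1}|K_1-K_2|.\eqno{(\ast)}
$$
Let $U$ be the solution along $[x,y]$ with $U(0)=a$. It takes values in $[a,b]$. Comparing it with $J'/J$ on $[1,T]$ gives $\log E(x,y)=\int_0^TU+O(1)$. By $(\ast)$ this integral is additive along a geodesic up to $O(1)$, which proves (b).

For (c) we may assume $x=x'$, by symmetry. The points of $[x,y]$ and $[x,y']$ at distance $t$ from $x$ are at distance $O(e^{-a(T-t)})$ from each other. Since $K$ is Lipschitz, the right-hand side of $(\ast)$ is bounded, and (c) follows.

Part (d) is clear if $d(z,y)\le D+1$. Otherwise use polar coordinates at $z$, in which the metric is $d\rho^2+J^2d\phi^2$. Every ray in the sector between the two given rays meets $[y,y']$. Hence $[y,y']$ and the circular arc from $y$ to $y'$ both lie within $2D$ of $y$, and at distance at least $1$ from $z$. By (c), $J\asymp E(z,y)$ on both. The segment therefore has length $\gg\theta E(z,y)$, and the arc has length $\ll\theta E(z,y)$.
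\end{proof}

\subsection{Broken geodesics}
\begin{lem}\label{lem-broken}
There is $\Theta_0>0$ with the following property. Let $\xi\colon\RR\to\tX$ be a unit speed broken geodesic whose exterior angles have sum at most $\Theta\le\Theta_0$ on every interval of length $1$. Then
$$
d(\xi(s),\xi(t))\ge(1-C\Theta^2)|s-t|,
$$
and $\xi$ lies within $C\Theta$ of a unique complete geodesic.

In particular, suppose that $\xi$ covers a closed curve of length $\lambda$. Then this curve is homotopic to a geodesic loop without corner, of length at least $(1-C\Theta^2)\lambda$, by a homotopy moving points by at most $C\Theta$.
\end{lem}

\begin{proof}
For $t>s$ let $\psi(t)$ be the angle between $\xi'(t)$ and the direction pointing away from $\xi(s)$. It vanishes initially, satisfies $\psi'\le-a\sin\psi$ along geodesic pieces, and increases at a corner by at most the exterior angle. So as long as $\psi\le\pi/2$ we have $\psi\le\Theta\sum_{j\ge0}e^{-aj/2}$. If $\Theta_0$ is small, this bound persists for all $t>s$. The derivative of $d(\xi(s),\xi(t))$ is $\cos\psi$, which gives the first assertion.

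Let $s<t<s'$, and apply the bound on $\psi$ forward from $s$ and backward from $s'$. The triangle with vertices $\xi(s),\xi(t),\xi(s')$ has angle $\pi-O(\Theta)$ at $\xi(t)$. By comparison with curvature $-a^2$, this vertex lies within $O(\Theta)$ of the opposite side. Letting $s\to-\infty$ and $s'\to\infty$ gives the geodesic. It is unique because its endpoints are those of $\xi$. A deck transformation preserving $\xi$ preserves this geodesic, and nearest point projection gives the homotopy.
\end{proof}

\subsection{Triangulations}
By a triangulation of $X$ we mean a locally finite simplicial triangulation by geodesic triangles.

\begin{lem}\label{lem-charts}
There are finitely many triangulations and a number $r_0>0$ such that each simple closed geodesic is at distance more than $r_0$ from all vertices of at least one of them.
\end{lem}

\begin{proof}
A geodesic that goes far into a cusp and returns must cross itself. So the simple closed geodesics lie in a compact set, and their closure in the Hausdorff metric is compact. It suffices to show that each element $\Lambda$ of this closure is nowhere dense. Indeed, we can then move the vertices of a triangulation off $\Lambda$, and this triangulation serves for all geodesics near $\Lambda$.

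The preimage of $\Lambda$ in $\tX$ is a union of disjoint complete geodesics, called leaves, and the leaf through a point varies continuously with the point. Suppose that it has an interior point. Then it contains a short arc transverse to the leaves. By connectedness, the leaves through this arc fill the region between the two extreme ones. That region contains a half-plane, hence balls of arbitrarily large radius. As $\Lambda$ is compact, it follows that $\Lambda=X$. So $X$ is closed and has a continuous line field, contradicting $\chi(X)<0$.
\end{proof}

\subsubsection{Situation}\label{sit}
We fix one of these triangulations. Let $\cG$ be the set of simple closed geodesics at distance more than $r_0$ from its vertices. They meet only finitely many triangles. A member of $\cG$ meets a triangle in \emph{chords}, each joining two different sides. There is $\lambda_0>0$ such that points on different sides of one of these triangles, both at distance at least $r_0$ from the vertices, are at least $\lambda_0$ apart.

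A geodesic meeting an edge at a very small angle passes close to an endpoint of that edge. So members of $\cG$ cross edges at angles bounded below. Consequently there is $\rho_0>0$ with the following property:
\begin{itemize}
\item[$(\dagger)$] if a lift of a member of $\cG$ crosses an edge at time $t$, then every geodesic that stays within $\rho_0$ of it during $[t-\lambda_0,t+\lambda_0]$ crosses the same edge.
\end{itemize}

\subsection{Words and crossings}
A \emph{word} $u$ of length $|u|=m\ge0$ is the sequence of $m+1$ edges, each with a direction of crossing, met by a path that never enters and leaves a triangle through the same side. We write $\bar u$ for the reversed word. If $u$ ends with the first term of $u'$, then $uu'$ is their concatenation, of length $|u|+|u'|$.

We say that $u$ \emph{occurs} if a member of $\cG$ follows it, in either direction. In that case we lift $u$ to $\tX$, take the midpoints $x,y$ of its first and last edges, and define its \emph{width} by
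$$
w(u):=1/E(x,y).
$$
If $u$ does not occur we set $w(u):=0$. By Lemma~\ref{lem-divergence}, for occurring words we have
\begin{equation}\label{eq-width}
w(\bar u)=w(u)\le1,\qquad e^{-C|u|}\ll w(u)\ll e^{-c|u|},\qquad w(uu')\asymp w(u)w(u').
\end{equation}
In particular $w(u)\ll w(u')$ whenever $u'$ is a subword of $u$.

\begin{dfn}
Two geodesics $\alpha,\beta\in\cG$ \emph{cross along} $u$ if, suitably oriented, they both follow $u$ in such a way that
\begin{itemize}
\item they enter the triangle before $u$ through different sides, and leave the triangle after $u$ through different sides;
\item the one that enters on the left leaves on the right.
\end{itemize}
For a finite set $F\subset\cG$, let $w(F)$ be the largest width of a word along which two members of $F$ cross. We set $w(F)=0$ if there is no such word.
\end{dfn}

Let $z$ be an intersection point of distinct $\alpha,\beta\in\cG$. Their chords through $z$ in a triangle have a side in common. We orient both toward such a side, and let $\theta(z)$ be the angle between them.

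\begin{lem}\label{lem-angle}
Each intersection point $z$ of $\alpha$ and $\beta$ gives a word $u$ along which they cross, and each such word arises in this way. Moreover
$$
\theta(z)^2\asymp w(u),\qquad |u|\ll\ell(\alpha)+\ell(\beta).
$$
\end{lem}

\begin{proof}
Lifts meeting over $z$ cross a common edge. Let $u$ be the maximal word containing it that both follow. It is finite because the lifts diverge. Glue the triangles along $u$, including the one before and the one after, into a disc. The two lifts cross exactly once in this disc, so their endpoints on its boundary are linked. This says that they cross along $u$. Conversely, linked endpoints force an intersection. Two periodic sequences that agree on a stretch longer than the sum of their periods agree everywhere, and this bounds $|u|$.

Parametrize the lifts so that they meet at time $0$, at a point we also call $z$, and put $\theta=\theta(z)$. Let $y_+=\alpha(T)$ be the point where $\alpha$ leaves the last triangle. Both lifts meet this triangle, so their distance at time $T+\lambda_0$ is bounded. Lemma~\ref{lem-divergence} gives $\theta E(z,y_+)\ll1$. It also shows, by convexity of distance, that the lifts stay within $O(\theta E(z,y_+))$ of each other during $[T-\lambda_0,T+\lambda_0]$. They leave through different sides, so $(\dagger)$ gives $\theta E(z,y_+)\gg1$.

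In the same way $\theta E(y_-,z)\asymp1$ at the other end. Hence $\theta^{-2}\asymp E(y_-,y_+)\asymp1/w(u)$.
\end{proof}

\subsection{Normal coordinates}
A \emph{normal system} is a finite collection of closed curves that avoid the vertices and are cut by the edges into arcs, each joining two different sides of a triangle. The curves may intersect. Each arc cuts off a corner of its triangle, and the \emph{coordinates} of the system are the numbers of arcs at each corner. They determine, and are determined by, the numbers of crossings of the edges. We write $|v|$ for the sum of the coordinates of $v$.

For the coordinate vector $v$ of any normal system there is an embedded normal system $c_v$ with these coordinates, unique up to isotopy through normal systems. Let $\ell(v)$ be the infimum of the lengths of systems freely homotopic to $c_v$ in $X$. Since $c_{mv}$ consists of $m$ parallel copies of $c_v$, we have $\ell(mv)=m\ell(v)$. A geodesic $\gamma\in\cG$ is determined by its coordinate vector $v(\gamma)$, and $|v(\gamma)|\asymp\ell(\gamma)$.

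\begin{lem}\label{lem-minimal}
Every normal system with coordinates $v$ has length at least $\ell(v)$.
\end{lem}

\begin{proof}
By continuity we may assume that its crossing points with the edges are distinct. In each triangle, join these points in pairs by chords between different sides, with least total length. Suppose that two such chords $[x,y]$ and $[x',y']$ cross. We may assume that $x,x'$ lie on the same side. Then $[x,y']$ and $[x',y]$ also join different sides and have smaller total length, a contradiction. So the chords form an embedded normal system. It has coordinates $v$ and is no longer than the given one.
\end{proof}

\section{Subdivision of the cone of weights}\label{sec-subdivision}
\subsection{Slit systems and cells}
\subsubsection{The band surface}
We thicken the train track dual to the triangulation. Take a rectangle, called a \emph{hub}, for each edge crossed by a member of $\cG$. Take a rectangle, called a \emph{band}, for each corner cut off by a member of $\cG$. All rectangles are foliated by vertical segments. To each vertical side of a hub we attach the ends of the one or two bands on that side, along consecutive intervals, in the order in which they lie in $X$. Call the result $N$.

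A common endpoint of two consecutive attaching intervals is a \emph{fork}. A \emph{strand} is a path transverse to the vertical segments. The hubs met by a strand form a word.

\subsubsection{Slits}
A \emph{slit system} $S$ consists of disjoint embedded strands, one for each fork $\kappa$ of $N$. The slit of $\kappa$ starts at $\kappa$, heading into the adjacent hub. It ends, at its \emph{tip}, on arriving at the side of a hub. Its word $u_\kappa$ runs from the hub at $\kappa$ to the hub at its tip. A slit may consist of the point $\kappa$ alone, in which case $|u_\kappa|=0$.

Cutting $N$ along $S$ gives a surface $N_S$, again made of hubs and bands. Any positive number of bands may now be attached to a side of a hub. The forks of $N_S$ are the tips of the slits.

The graph of hubs and bands of $N_S$ is homotopy equivalent to $N$, and its valences are at least $2$. So its edges form a bounded number of \emph{branches}, that is, maximal chains joined at vertices of valence $2$. The bound is independent of $S$.

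\subsubsection{Weights}
A \emph{weight} on $N_S$ assigns a real number to each band, with equal sums on the two sides of each hub. It is constant on branches. Adding over the pieces of each band of $N$ gives a weight on $N$. We check in \S\ref{moves} that this identifies the real weights on $N_S$ with those on $N$, and likewise the integer weights.

Let $\cC(S)$ be the cone of weights that are non-negative on $N_S$. An integer point $v\in\cC(S)$ is represented by disjoint closed strands in $N$ that avoid the slits and have the same words as the components of $c_v$.

\begin{dfn}
A \emph{cell} is a pair $(S,\cC)$, where $S$ is a slit system and $\cC$ is a face of $\cC(S)$.
\end{dfn}

In terms of its weights on branches, $\cC$ is cut out of an orthant of bounded dimension by equations with bounded integer coefficients. Hence it has a bounded number of extremal rays. Each is spanned by an integer vector whose weights \emph{on $N_S$} are bounded. We call these vectors the \emph{generators} of the cell.

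\subsubsection{Moves}\label{moves}
Consider the tip of the slit of $\kappa$, on a hub of $N_S$. Let $e_1,\dots,e_k$ be the band ends on the side of the tip, and $f_1,\dots,f_q$ those on the other side. Number both from left to right, as seen along the slit. Suppose that the tip lies between $e_i$ and $e_{i+1}$, and set
$$
\varphi_j(v):=v(e_1)+\dots+v(e_i)-v(f_1)-\dots-v(f_j),\qquad 0\le j\le q.
$$
On $\cC(S)$ we have $\varphi_0\ge\varphi_1\ge\dots\ge\varphi_q$ and $\varphi_0\ge0\ge\varphi_q$.

A \emph{move at $\kappa$} extends the slit across the hub and through one band $f_j$, giving a slit system $S_j$. Every slit system arises from the trivial one by moves. The move cuts $f_j$ into two bands, and the equations at the hubs force their weights to be $\varphi_{j-1}(v)$ and $-\varphi_j(v)$. This gives the identification of weights claimed above, and
$$
\cC(S_j)=\cC(S)\cap\{\varphi_{j-1}\ge0\ge\varphi_j\}.
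$$
If $(S,\cC)$ is a cell and $\cC_j:=\cC\cap\cC(S_j)$, then the $(S_j,\cC_j)$ are cells, and the $\cC_j$ cover $\cC$.

To \emph{subdivide} $(S,\cC)$ at $\kappa$ is to keep only those $\cC_j$ of the same dimension as $\cC$, without repetitions. These closed cones still cover $\cC$. Their relative interiors are disjoint. Indeed, suppose that $j<j'$ and $\cC_j\cap\cC_{j'}$ has full dimension. Then $\varphi_j,\dots,\varphi_{j'-1}$ vanish on it, hence on $\cC$, and so $\cC_j=\cC_{j'}=\cC$.

\subsection{Depth and crossings}
\begin{dfn}
Let $0<\eta\le1$. A slit system is \emph{$\eta$-deep} if $w(u_\kappa)\le\eta$ for every $\kappa$. It is \emph{$\eta$-shallow} if each $u_\kappa$ either has length $0$, or has width greater than $\eta$ after its last term is removed. A slit system or cell has \emph{depth $\eta$} if both conditions hold.
\end{dfn}

An $\eta$-shallow system is $\eta'$-shallow for all $\eta'\le\eta$. It stays $\eta$-shallow under moves at forks with $w(u_\kappa)>\eta$. By \eqref{eq-width}, any sequence of such moves terminates, and it ends in a system of depth $\eta$.

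\begin{lem}\label{lem-deep}
Let $S$ be $\eta$-deep, and represent members of $\cG$ with coordinates in $\cC(S)$ by strands in $N_S$.
\begin{itemize}
\item[(a)] If two such strands start in the same hub of $N_S$, follow a word $u$, and then take different bands of $N$, then $w(u)\ll\eta$.
\item[(b)] If $F\subset\cG$ is finite and $v(F)\subset\cC(S)$, then $w(F)\ll\eta^2$.
\end{itemize}
\end{lem}

\begin{proof}
We work in the universal cover of $N$. In (a) we may arrange that the strands meet in the initial hub. They separate on the two sides of a fork $\kappa$. The slit of $\kappa$ runs backward between them and crosses neither, so it ends before their meeting point. Thus $\bar u_\kappa$ is a terminal subword of $u$, and $w(u)\ll w(u_\kappa)\le\eta$.

For (b), strands that cross along $u$ exchange their order. So they meet, and pass through a common hub of $N_S$ somewhere along $u$. Apply (a) in both directions from this hub, and use \eqref{eq-width}.
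\end{proof}

The next lemma says that a family need not be divided before the scale of its widest crossing is reached.

\begin{lem}\label{lem-free}
There is $c_1>0$ with the following property. Let $S$ be $\eta$-shallow, and let $F\subset\cG$ be finite, with $v(F)\subset\cC(S)$ and $w(F)\le c_1\eta^2$. Then at every fork there is a move with $v(F)\subset\cC(S_j)$.
\end{lem}

\begin{proof}
Suppose that there is no such move at $\kappa$, and use the notation of \S\ref{moves}. Let $j\ge1$ be least such that $\varphi_j\le0$ on $v(F)$. Then $\varphi_{j-1}(v(\beta))<0$ for some $\beta\in F$. So $j\ge2$, and by minimality $\varphi_{j-1}(v(\alpha))>0$ for some $\alpha\in F$.

Let $\kappa'$ be the fork whose tip lies between $f_{j-1}$ and $f_j$. The two inequalities give a strand of $\alpha$ that enters the hub left of the tip of $\kappa$ and leaves right of the tip of $\kappa'$, and a strand of $\beta$ that does the opposite.

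Follow both strands backward, with the slit of $\kappa$ between them. Stop when the slit reaches $\kappa$, or when the three do not all take the same band of $N$. In either case the two strands now take different bands, with that of $\alpha$ on the left. Their common word up to this point is a terminal subword $u'$ of $u_\kappa$. Going forward, we similarly get a terminal subword $u''$ of $u_{\kappa'}$, after which $\alpha$ leaves on the right. So $\alpha$ and $\beta$ cross along $u'\,\overline{u''}$.

Both $u'$ and $u''$ occur. Since $S$ is $\eta$-shallow, \eqref{eq-width} gives $w(u'),w(u'')\gg\eta$. Hence $w(F)\gg\eta^2$, which is impossible if $c_1$ is small.
\end{proof}

\subsection{Initial cells}
The space of normal coordinates has extra dimensions coming from the vertices. A bounded number of moves removes them.

\begin{prop}\label{prop-initial}
There are $\eta_0\in(0,1]$ and finitely many cells, of depth $\eta_0$ and dimension at most $n$, whose cones cover $v(\cG)$.
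\end{prop}

\begin{proof}
Let $\eta_0$ be small. Starting from the trivial slit system, and keeping all outcomes of each move, we obtain finitely many systems $S$ of depth $\eta_0$ whose cones cover $v(\cG)$. For each $S$, let $\cC$ be the face of $\cC(S)$ supported on the bands of $N_S$ used by members of $\cG$ with coordinates in $\cC(S)$. We show that $\dim\cC\le n$.

Let $v\in\cC$ be integral, and consider one closed strand in its representative. It passes through a periodic sequence of hubs of $N_S$, corresponding to a sequence of edges $\epsilon_i$ in $\tX$. The band from the $i$th hub to the next is used by a member of $\cG$. Choose one, periodically in $i$, and let $\gamma_i$ be its corresponding lift, which crosses $\epsilon_i$ and $\epsilon_{i+1}$.

The strands of $\gamma_{i-1}$ and $\gamma_i$ share the $i$th hub. By Lemma~\ref{lem-deep}(a) and \eqref{eq-width}, they follow the same word for at least $c\log(1/\eta_0)-C$ steps on both sides of $\epsilon_i$. So they cross $\epsilon_i$ at points and in directions that differ by $o(1)$ as $\eta_0\to0$, uniformly. The broken geodesic through the points $\gamma_i\cap\epsilon_i$ therefore has sides of length at least $\lambda_0$ and exterior angles $o(1)$. It stays at distance at least $r_0-o(1)$ from the vertices.

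By Lemma~\ref{lem-broken}, if $\eta_0$ is small, the corresponding component of $c_v$ is homotopic to a closed geodesic in the complement of the vertices. This complement retracts onto the dual graph of the triangulation, in which normal curves are reduced cycles. So the component and its geodesic have the same coordinates.

It follows that $c_v$ is an integral multicurve of length $O(|v|)$ whose isotopy class in $X$ determines $v$. Hence $\cC$ has $O(T^n)$ integer points with $|v|\le T$. As $\cC$ is a rational cone, $\dim\cC\le n$.
\end{proof}

\subsection{A volume estimate}
For $s\ge1$ and a cell $(S,\cC)$ we define
$$
\Psi_s(\cC):=\max\prod_{i=1}^m\frac{s}{|v_i|},
$$
where the maximum is over all $m\ge0$ and all linearly independent integer vectors $v_1,\dots,v_m\in\cC$. Clearly
\begin{equation}\label{eq-psi}
1\le\Psi_s(\cC)\le s^{\dim\cC},\qquad \Psi_s(\cC')\le\Psi_s(\cC)\quad\text{if }\cC'\subset\cC.
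\end{equation}

Repeated subdivision produces a rooted tree of cells. The following bound is uniform in the cell at the root, however long its slits are.

\begin{prop}\label{prop-volume}
Let $(S_j,\cC_j)$ be the leaves of a tree of subdivisions with root $(S,\cC)$ and height at most $s$. Then
$$
\sum_j\Psi_s(\cC_j)\ll\Psi_s(\cC).
$$
\end{prop}

\begin{proof}
Let $W$ be the span of $\cC$ and $d=\dim W$. Normalize volume on $W$ so that its lattice of integer points has covolume $1$.

If a branch of $N_S$ has $t$ bands, give each of them the mass $\min(1,s/t)$. For $v\in\cC$, let $\|v\|$ be the sum over the bands of $N_S$ of mass times weight. This is a linear function, positive on $\cC\setminus\{0\}$, and $\|v\|\le|v|$. For integral $v$ we also have
$$
\|v\|\ge\min(|v|,s),
$$
since either $v$ is supported on branches with at most $s$ bands, or one branch contributes at least $s$. For $\cC'\subset\cC$ put $B(\cC'):=\{v\in\cC':\|v\|\le s\}$.

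We first bound $\vol B(\cC)$ from above. By Carath\'eodory's theorem, $B(\cC)$ is covered by boundedly many simplices with vertices $0$ and $sz_i/\|z_i\|$, where $z_1,\dots,z_d$ are independent generators. The index of the lattice they span is the greatest common divisor of the maximal minors of their branch weights, so it is bounded. Hence each simplex has volume
$$
\ll\prod_{i=1}^d\frac{s}{\|z_i\|}\le\prod_{i=1}^d\max\Big(1,\frac{s}{|z_i|}\Big)\le\Psi_s(\cC).
$$

Next we bound $\vol B(\cC_j)$ from below. The total mass of $N_S$ is $O(s)$. Give each band of $N_{S_j}$ the mass of the band of $N_S$ containing it. A move duplicates one band, so the total mass of $N_{S_j}$ is also $O(s)$. Therefore each generator $z$ of $(S_j,\cC_j)$ has $\|z\|\ll s$.

Take $v_1,\dots,v_m$ attaining $\Psi_s(\cC_j)$, and extend them by generators of $\cC_j$ to a basis $v_1,\dots,v_d$ of $W$. The simplex with vertices $0$ and $sv_i/\|v_i\|$ lies in $B(\cC_j)$, so
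$$
\vol B(\cC_j)\ge\frac1{d!}\prod_{i=1}^d\frac{s}{\|v_i\|}\gg\Psi_s(\cC_j).
$$
The sets $B(\cC_j)$ have disjoint interiors in $B(\cC)$, and the assertion follows.
\end{proof}

\section{Interpolation by hyperplanes}\label{sec-interpolation}
\subsection{The length of a sum}
We bound the failure of additivity of length from both sides, in terms of widths.

\begin{lem}\label{lem-gain}
If $\alpha,\beta\in\cG$ cross along $u$, there is a normal system with coordinates $v(\alpha)+v(\beta)$ and length at most $\ell(\alpha)+\ell(\beta)-c\,w(u)$.
\end{lem}

\begin{proof}
Let $z$ be the corresponding intersection point, and orient $\alpha,\beta$ as in the definition of $\theta=\theta(z)$. At $z$, join the incoming arc of each curve to the outgoing arc of the other. This gives a normal curve with coordinates $v(\alpha)+v(\beta)$. It has two corners of exterior angle $\theta$.

Fix $r_1>0$ so that every ball of radius $2r_1$ centered on a member of $\cG$ is embedded and meets at most one edge. At one corner, take the two adjacent segments of a common length $t\in[r_1,2r_1)$, with far endpoints not on an edge. Replace them by the segment joining these endpoints. The old path crosses the edge at most once, because the curve is normal. So the new one crosses it equally often, and the curve stays normal with the same coordinates.

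By comparison with curvature $-b^2$, the length $t'$ of the new segment satisfies
$$
\cosh(bt')\le\cosh(2bt)-\sinh^2(bt)(1-\cos\theta).
$$
Hence $2t-t'\gg\theta^2$, and we conclude by Lemma~\ref{lem-angle}.
\end{proof}

\begin{lem}\label{lem-loss}
Let $L\ge2$ and $d\le n$. Let $F=\{\gamma_0,\dots,\gamma_d\}\subset\cG$ consist of distinct geodesics of length at most $L+1$. Then
$$
\ell\Big(\sum_iv(\gamma_i)\Big)\ge\sum_i\ell(\gamma_i)-CL^5w(F).
$$
\end{lem}

\begin{proof}
We may assume that $L^4w(F)$ is less than a small constant, as otherwise the right-hand side is negative for large $C$. By Lemma~\ref{lem-angle}, all angles $\theta(z)$ between the $\gamma_i$ are $O(w(F)^{1/2})$. So by $(\dagger)$, two chords that meet cut off the same corner.

The chords at a given corner are graphs over the polar angle at its vertex. Replace them by the arcs formed by the nearest point on each ray, the second nearest, and so on. Join these arcs in order across the edges. The resulting system of closed broken geodesics has length $\sum_i\ell(\gamma_i)$. A small perturbation makes it embedded and normal, so it is homotopic to $c_v$, where $v=\sum_iv(\gamma_i)$.

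There are $O(L)$ chords, hence $O(L^2)$ corners, each with exterior angle $O(w(F)^{1/2})$. Every component has length at least $\lambda_0$. So Lemma~\ref{lem-broken} applies to each component with $\Theta\ll L^2w(F)^{1/2}$. Straightening the system shortens it by $O(L\Theta^2)$.
\end{proof}

\subsection{Dropping the dimension}
For non-empty $F\subset\cG$, let $\dim F$ be the dimension of the affine span of $v(F)$. The next proposition shows that, among geodesics of equal length, a subfamily with much smaller crossing angles lies in a proper affine subspace.

\begin{prop}\label{prop-interpolation}
There is $C_2>0$ with the following property. Let $L\ge2$ and $0\le\Delta\le1$. Let $F\subset\cG$ consist of geodesics with lengths in $[L,L+\Delta]$, and let $F'\subset F$ be non-empty. If $\dim F'=\dim F\le n$, then
$$
w(F)\le C_2L^n\big(L^5w(F')+\Delta\big).
$$
\end{prop}

\begin{proof}
We may assume $w(F)>0$. Choose $\alpha,\beta\in F$ crossing along a word of width $w(F)$. Let $d=\dim F$, and choose $\gamma_0,\dots,\gamma_d\in F'$ with affinely independent coordinates $v_0,\dots,v_d$.

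The matrix with columns $(1,v_i)$ has a non-zero maximal minor that uses the row of ones. All its other entries are $O(L)$. By Cramer's rule there are integers $q\ge1$ and $a_0,\dots,a_d$, all of size $O(L^d)$, such that
$$
q\big(v(\alpha)+v(\beta)\big)=\sum_ia_iv_i,\qquad \sum_ia_i=2q.
$$
Put $Q:=\max_i|a_i|$. Then
$$
Q\sum_iv_i=q\big(v(\alpha)+v(\beta)\big)+\sum_i(Q-a_i)v_i.
$$
The right-hand side is represented by $q$ copies of the system in Lemma~\ref{lem-gain} together with $Q-a_i$ copies of each $\gamma_i$. So Lemma~\ref{lem-minimal} gives
$$
Q\,\ell\Big(\sum_iv_i\Big)\le(d+1)Q(L+\Delta)-cq\,w(F).
$$
On the other hand, Lemma~\ref{lem-loss} gives
$$
Q\,\ell\Big(\sum_iv_i\Big)\ge(d+1)QL-CQL^5w(F').
$$
Comparing the two, and using $q\ge1$ and $Q\ll L^n$, we obtain the result.
\end{proof}

\section{Proof of the upper bounds}\label{sec-counting}
We first prove a counting theorem for the family $\cG$, and then deduce the upper bounds stated in the introduction.

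\subsection{The general counting theorem}
Fix $L\ge2$ and $0\le\Delta\le1$. Let $\cG(L,\Delta)$ be the set of members of $\cG$ with length in $[L,L+\Delta]$. We call $F\subset\cG(L,\Delta)$ a \emph{block} if
$$
w(F)\le2C_2L^n\Delta.
$$
A set with at most one element is a block.

\begin{thm}\label{thm-general}
The set $\cG(L,\Delta)$ is a union of $O((\log L)^n)$ blocks.
\end{thm}

The inductive step is the following proposition. We put $s:=C_3\log L$ for a sufficiently large constant $C_3$.

\begin{prop}\label{prop-step}
Let $(S,\cC)$ be a cell of some depth $\eta$, with $\dim\cC\le n$. Let $F\subset\cG(L,\Delta)$ satisfy $v(F)\subset\cC$, and suppose that $F$ is not a block. Then there are cells $(S_j,\cC_j)$, each of some depth, with $\cC_j\subset\cC$, such that:
\begin{itemize}
\item[(a)] the sets $F_j:=\{\gamma\in F:v(\gamma)\in\cC_j\}$ cover $F$;
\item[(b)] $\dim F_j<\dim F$ whenever $F_j\ne\emptyset$;
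\item[(c)] $\sum_j\Psi_s(\cC_j)\ll\Psi_s(\cC)$.
\end{itemize}
\end{prop}

\begin{proof}
As $F$ is not a block, $w(F)>0$. Put
$$
\eta':=\min\big(\eta,(w(F)/c_1)^{1/2}\big).
$$

\medskip\noindent{\sc Step 1.} We find a single cell $(S',\cC')$ of depth $\eta'$ with $v(F)\subset\cC'\subset\cC$. If $\eta'=\eta$ we take $(S,\cC)$. Otherwise $w(F)=c_1\eta'^2$ and $S$ is $\eta'$-shallow. While some fork has $w(u_\kappa)>\eta'$, we make the move there given by Lemma~\ref{lem-free}. This leads to the required cell. The number of moves may be very large, but $\Psi_s(\cC')\le\Psi_s(\cC)$ by \eqref{eq-psi}.

\medskip\noindent{\sc Step 2.} Put $\eta'':=c_4L^{-(n+5)/2}\eta'$, where $c_4\in(0,1)$ is a small constant. Starting from $(S',\cC')$, subdivide repeatedly at forks with $w(u_\kappa)>\eta''$. Let $(S_j,\cC_j)$ be the leaves of the resulting tree. They have depth $\eta''$ and their cones cover $\cC'$, which gives (a).

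By Lemma~\ref{lem-deep}(b),
$$
w(F_j)\ll\eta''^2\ll c_4^2L^{-n-5}w(F).
$$
So if $c_4$ is small, $C_2L^{n+5}w(F_j)\le w(F)/2$. Also $C_2L^n\Delta<w(F)/2$, since $F$ is not a block. Proposition~\ref{prop-interpolation} now gives (b).

By \eqref{eq-width}, a slit of $S'$ that has been extended $t$ times has width $O(\eta'e^{-ct})$. So each slit is extended $O(\log L)$ times along any path in the tree. The number of slits is fixed. Hence the tree has height at most $s$ if $C_3$ is large, and (c) follows from Proposition~\ref{prop-volume}.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm-general}}]
Let $(S,\cC)$ be a cell of some depth with $\dim\cC\le n$. We claim that a set $F\subset\cG(L,\Delta)$ with $v(F)\subset\cC$ and $\dim F\le d$ is a union of at most $C^d\Psi_s(\cC)$ blocks, for a constant $C\ge1$. This is clear if $F$ is a block, since $\Psi_s\ge1$, and that covers the case $d=0$. Otherwise it follows from Proposition~\ref{prop-step} by induction on $d$.

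Apply the claim with $d=n$ to each cell of Proposition~\ref{prop-initial}. By \eqref{eq-psi}, these cells have $\Psi_s(\cC)\le s^n$.
\end{proof}

\subsection{Deduction of the statements in the introduction}
\subsubsection{Proof of Theorems~{\rm\ref{thm:window}} and~{\rm\ref{thm:upper}}}
Apply Theorem~\ref{thm-general} to each triangulation of Lemma~\ref{lem-charts}. By Lemma~\ref{lem-angle}, two members of a block meet only at angles $O(L^{n/2}\Delta^{1/2})$. This proves the first assertion of Theorem~\ref{thm:window}.

If two geodesics of $\cG$ of length at most $L+1$ meet, they cross along a word of length $O(L)$. By \eqref{eq-width}, its width is at least $e^{-O(L)}$. So when $\Delta=e^{-CL}$ with $C$ large, the members of a block are pairwise disjoint. There are then at most $3g-3+p$ of them. This proves the second assertion, which contains Theorem~\ref{thm:upper}. \qed

\subsubsection{Proof of Corollary~{\rm\ref{cor:nonsimple}}}
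By a theorem of Scott \cite{Sco}, each closed geodesic on a hyperbolic surface lifts, with degree one, to a simple closed curve in some finite cover. The least degree of such a cover depends only on the orbit of its homotopy class under homeomorphisms of $X$. Classes with at most $k$ self-intersections form finitely many orbits. So their degrees are bounded by some $D_k$.

There are finitely many covers of degree at most $D_k$. Each is admissible for the pulled back metric, with exponent at most $3D_k|\chi(X)|$ in Theorem~\ref{thm:upper}. Distinct geodesics of length $L$ have distinct simple lifts, also of length $L$. Summing over the covers proves the corollary. \qed

\section{Metrics with large multiplicities}\label{sec-examples}
\subsection{Dehn twists}
We need a standard estimate. The case of two intersection points is in \cite[\S3]{MP}.

\begin{lem}\label{lem-twist}
Let $\alpha,\delta$ be simple closed geodesics of an admissible metric, meeting in $\iota\ge1$ points. Let $\gamma$ be the geodesic obtained from $\delta$ by $m\ge1$ Dehn twists about $\alpha$. Then
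$$
|\ell(\gamma)-m\iota\,\ell(\alpha)|\le\ell(\delta).
$$
\end{lem}

\begin{proof}
Inserting $m$ copies of $\alpha$ at each intersection point gives $\ell(\gamma)\le\ell(\delta)+m\iota\,\ell(\alpha)$.

Both $\delta$ and $\gamma$ are in minimal position with $\alpha$. So $\alpha$ cuts them into arcs $\delta_1,\dots,\delta_\iota$ and $\gamma_1,\dots,\gamma_\iota$, where $\gamma_j$ is obtained from $\delta_j$ by sliding its endpoints along $\alpha$. Let $x_j,y_j$ be these two displacements, signed by the boundary orientation of $X$ cut along $\alpha$. The two displacements at each intersection point add up to $\pm m\ell(\alpha)$, always with the same sign. Hence $|\sum_j(x_j+y_j)|=m\iota\,\ell(\alpha)$.

Lift $\delta_j$ and $\gamma_j$ so that they join the same two lifts of $\alpha$. If $x_j,y_j$ have the same sign, the lifted arcs cross, and the triangle inequality gives $|x_j|+|y_j|\le\ell(\delta_j)+\ell(\gamma_j)$. Otherwise it gives $\big||x_j|-|y_j|\big|\le\ell(\delta_j)+\ell(\gamma_j)$. In both cases the left-hand side is $|x_j+y_j|$. Summing over $j$ gives $m\iota\,\ell(\alpha)\le\ell(\delta)+\ell(\gamma)$.
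\end{proof}

\subsection{One perturbation}
\subsubsection{Situation}
Fix a smooth admissible metric $\fg_0$. Let $X_0$ be the compact complement of its open cusp neighborhoods, and let $X_1$ be the closed $4$-neighborhood of $X_0$. Let $\cU$ be the set of metrics $e^{2f}\fg_0$ with $f$ smooth, supported in $X_1$, and $\|f\|_{C^2}<\e_0$.

We take $\e_0$ so small that all these metrics are $2$-bi-Lipschitz to $\fg_0$ and have curvature in one interval $[-b^2,-a^2]$. Their injectivity radii are then uniformly bounded below on compact sets. In this section, constants depend only on $\fg_0$ unless indicated otherwise.

\begin{prop}\label{prop-perturb}
For every integer $r\ge2$ there is $A_r>0$ with the following property. Let $\fg\in\cU$, let $\Gamma$ be a finite set of closed $\fg$-geodesics, and let $R$ be large in terms of $\fg,\Gamma,r$. Then there is a smooth function $f$ such that:
\begin{itemize}
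\item[(a)] $f$ vanishes near the members of $\Gamma$, $\|f\|_{C^r}\le e^{-R}$, and $e^{2f}\fg\in\cU$;
\item[(b)] $e^{2f}\fg$ has at least $cR^n$ simple closed geodesics of length exactly $e^{A_rR}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\alpha_1,\dots,\alpha_k$ be the simple closed $\fg$-geodesics of length at most $R$ that are not in $\Gamma$. Then $k\asymp R^n$. We may assume that the members of $\Gamma$ also have length at most $R$. Put
$$
B:=4b+1,\qquad\rho:=e^{-BR},\qquad A_r:=2(Br+2),\qquad L:=e^{A_rR}.
$$

\medskip\noindent{\sc Step 1.} We find $x_i\in\alpha_i$ such that the ball of radius $\rho$ about $x_i$ lies in $X_1$, and meets the union of $\Gamma$ and all the $\alpha_j$ in just one diameter.

The geodesic $\alpha_i$ meets $X_0$. Let $I$ be a unit segment of a lift of $\alpha_i$, starting over $X_0$. The geodesics under consideration have total length $O(R^{n+1})$. So only $O(R^{n+1})$ of their lifts come within distance $1$ of $I$. For each lift other than the one containing $I$, the points of $I$ within $\rho$ of it form an interval. We claim that this interval has length less than $\sqrt\rho$.

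If not, the two lifts have unit tangent vectors $O(\sqrt\rho)$ apart at its midpoint. They then stay within $O(e^{2bR}\sqrt\rho)=O(e^{-R/2})$ of each other for time $2R$. They are the axes of deck transformations $h,h'$ with translation lengths at most $R$, which we orient in the same direction. So $(hh')^{-1}h'h$ moves the midpoint by $O(e^{-R/2})$, and is trivial for large $R$. But commuting elements have the same axis, a contradiction.

These intervals have total length $O(R^{n+1}\sqrt\rho)<1$. We let $x_i$ be the image of a point of $I$ outside them.

\medskip\noindent{\sc Step 2.} Fix a smooth function $\chi\colon\RR\to[0,1]$, supported in $(-1/4,1/4)$, with $\chi(0)=1$. Put $f_i:=\chi(d_\fg(x_i,\cdot)^2/\rho^2)$. These functions have disjoint supports, and $\|f_i\|_{C^r}\le C(\fg,r)\rho^{-r}$. For $t$ in the cube $[-L^{-1/2},L^{-1/2}]^k$ put
$$
f_t:=\sum_it_if_i,\qquad\fg_t:=e^{2f_t}\fg.
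$$
Since $L^{-1/2}\rho^{-r}=e^{-2R}$, every $f_t$ satisfies (a) when $R$ is large.

The gradient of $f_t$ is tangent to each $\alpha_i$, so $\alpha_i$ is still a geodesic for $\fg_t$. Its length $\ell_i(t_i)=\int_{\alpha_i}e^{t_if_i}$ depends only on $t_i$, and $\ell_i'(t_i)\asymp\rho$.

\medskip\noindent{\sc Step 3.} Fix, independently of $\fg$ and $R$, a finite filling family of simple closed curves. For each $i$ choose a member $\delta_i$ whose intersection number $\iota_i$ with $\alpha_i$ is positive. Then $\iota_i\ll R$. Let $\gamma_i$ be obtained from $\delta_i$ by
$$
m_i:=\big\lfloor L/(\iota_i\ell_i(0))\big\rfloor
$$
Dehn twists about $\alpha_i$. Let $\Phi_i(t)$ be the length of the $\fg_t$-geodesic in the class of $\gamma_i$. It is continuous in $t$. By Lemma~\ref{lem-twist},
$$
\Phi_i(t)-L=m_i\iota_i\big(\ell_i(t_i)-\ell_i(0)\big)+O(R^2).
$$
On the face $t_i=\pm L^{-1/2}$ of the cube, the first term has sign $\pm$ and absolute value $\gg L^{1/2}\rho/R\ge e^{2R}/R$. So $\Phi_i-L$ has sign $\pm$ on this face.

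This has two consequences. First, the classes $\gamma_i$ are distinct, because $\Phi_i\ne\Phi_j$ where $t_i=-t_j=L^{-1/2}$. Second, the Poincar\'e--Miranda theorem gives a point $t$ of the cube with $\Phi_i(t)=L$ for all $i$. The function $f=f_t$ satisfies (b).
\end{proof}

\subsection{Proof of Theorem~{\rm\ref{thm:lower}}}
We apply Proposition~\ref{prop-perturb} repeatedly, with parameters $r_j$ and $R_j\to\infty$, to obtain metrics $\fg_j=e^{2h_j}\fg_{j-1}$ in $\cU$. At step $j$, let $\Gamma$ consist of all geodesics produced at earlier steps. As $h_j$ vanishes near them, they remain geodesics of the same length.

Suppose that $f=\sum_jh_j$ converges in $C^4$. Then $e^{2f}\fg_0$ is admissible, since its curvature is at most $-a^2$ and $f$ is supported in $X_1$. Along each geodesic produced at step $j$, the sum of the later $h_i$ vanishes together with its gradient. So in the limit metric
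$$
m_X(L_j)\ge cR_j^n=cA_{r_j}^{-n}(\log L_j)^n,\qquad L_j:=e^{A_{r_j}R_j}.
$$

For (a), take $r_j=r$ for all $j$, and choose the $R_j$ with $\sum_je^{-R_j}$ as small as required.

For (b), fix any $r\ge4$ and take $r_j=r+j$. Choose $R_j$ as in (a), and also so large that $\e(L_j)\le cA_{r_j}^{-n}$. Then the series converges in every $C^k$ norm, its sum is as small as required in $C^r$, and $m_X(L_j)\ge\e(L_j)(\log L_j)^n$ for all $j$. Since $r$ is arbitrary, this proves (b). \qed

\end{document}
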